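\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\hp}{\mathbb H}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Irreducibility of Siegel Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gekeler has conjectured that the non-elliptic zeros of a classical Eisenstein
series form a single Galois orbit. In this paper we settle the geometric
counterpart of this problem in higher degree. For every $g\ge2$ and every even
$k>g+1$, the Siegel Eisenstein series of degree $g$ and weight $k$ is
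irreducible as a holomorphic function on the Siegel upper half-space, with
exactly three exceptions: $(g,k)=(2,8)$, $(2,14)$ and $(3,8)$. Outside these
cases it is therefore prime among the modular forms of every level. The main
step joins the zeros found by Rankin and Swinnerton-Dyer by explicit paths in
the degree two divisor. We close with the same result, in large weight, for
Eisenstein series on orthogonal groups of signature $(2,n)$.
\end{abstract}

\maketitle

\section{Introduction}

Siegel modular forms of degree $g$ are holomorphic functions on the half-space
$\hp_g$ which transform under $\Gamma_g=\Sp_{2g}(\Z)$. Their zeros cut out
divisors on the moduli space of principally polarized abelian varieties. The
basic examples are the Eisenstein series
\[
E_k^{(g)}(Z)=\sum_{\{C,D\}}\det(CZ+D)^{-k}\qquad(k>g+1\text{ even}),
\]
where the sum is over classes of coprime symmetric pairs. We ask how these
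functions factor.

In degree one, F. Rankin and Swinnerton-Dyer \cite{RS} show that the zeros of
$E_k^{(1)}$ in the standard fundamental domain lie on the unit circle. Gekeler
\cite{Ge} conjectures that the $j$-invariants of the non-elliptic zeros are the
roots of a polynomial which is irreducible over $\Q$, and Gonz\'alez \cite{Go}
proves this for infinitely many $k$. In a related direction, Duke \cite{Du} and
Ghate \cite{Gh} find all identities in which an eigenform is a product of two
eigenforms. Brown, Geller, Vicente and Walsh \cite{BGVW} study such identities
in degree two.

For $g\ge2$ the zero set is a hypersurface, so one can ask for irreducibility
over $\C$. Igusa \cite{Ig81} proves that Schottky's divisor in degree four is
irreducible, and Freitag \cite{Fr83,Fr91} studies prime Siegel modular forms
more generally. Following Mondello and Salvati Manni \cite{MS}, we call a
modular form \emph{totally prime} if it is irreducible as a holomorphic
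function. This means that its zero set in $\hp_g$ is one irreducible
hypersurface, along which it vanishes to first order. They prove that for
$g\ge3$ every modular form has finitely many irreducible analytic factors, and
they discuss theta series of weight $1/2$ and Schottky forms; Eisenstein
divisors are also mentioned there. To our knowledge, apart from a few small
weights, it was not known whether $E_k^{(g)}$ is irreducible even in the ring
of forms of level one. We give a complete answer.

\begin{theorem}\label{main}
Let $g\ge2$ and let $k>g+1$ be even. Then $E_k^{(g)}$ is totally prime if and
only if $(g,k)\notin\{(2,8),(2,14),(3,8)\}$.
\end{theorem}

The two exceptions in weight $8$ are squares of the theta series $\vartheta$ of
the $E_8$ lattice, and $E_{14}^{(2)}$ is $\vartheta$ times a totally prime form
of weight $10$. A nonconstant modular form of degree $g\ge2$ always has a zero,
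so we obtain the following.

\begin{cor}
Outside the three exceptional cases, the divisor of $E_k^{(g)}$ is irreducible
on $\Gamma\backslash\hp_g$ for every subgroup $\Gamma$ of finite index in
$\Gamma_g$, and $E_k^{(g)}$ is not a product of two nonconstant modular forms
of any level.
\end{cor}

In Section \ref{forms} we attach a component of the divisor of $E_k^{(2)}$ to
each simple zero of $E_k^{(1)}$. In Section \ref{join} we show that the
components attached to the zeros along the arc coincide. Proving irreducibility
at the boundary is a familiar strategy (cf.\ \cite{DM}). Here we carry it out
with the method of \cite{RS}, keeping one more term: on a suitable slice,
$E_k^{(2)}$ is close to $1+\tau^{-k}+\tau'^{-k}$. When $\tau'^{-k}$ travels
once around $-1$, each zero in $\tau$ slides along the arc to the next one.
Section \ref{factor} treats the zero at $e^{2\pi i/3}$, the small weights and
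the higher degrees.

In Section \ref{orth} we turn to even lattices $U\oplus U\oplus L(-1)$, where
$U$ is the hyperbolic plane and $L$ is positive definite, and to the Eisenstein
series $E_{k,L}$ of the standard cusp, defined in \eqref{EL}. This setting
includes the paramodular groups and the moduli spaces of polarized K3 surfaces.

\begin{theorem}\label{orthmain}
Let $L\ne0$ be an even positive definite lattice. Then $E_{k,L}$ is totally
prime for all sufficiently large even $k$.
\end{theorem}

We note that the second variable $\tau'$ is essential to our arguments. They do
not prove Gekeler's conjecture in degree one.

\section{$\Gamma_2$ and its modular forms}\label{forms}

We write a point
$\left(\begin{smallmatrix}\tau&z\\z&\tau'\end{smallmatrix}\right)$ of $\hp_2$
as $(\tau,z,\tau')$, with $\tau=x+iy$ and $\tau'=x'+iy'$. We put $\hp=\hp_1$,
$\rho=e^{2\pi i/3}$ and $E_k=E_k^{(2)}$. The group $\Gamma_2$ contains the
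involution $\sigma$ exchanging $\tau$ and $\tau'$. It also contains two copies
of $\SL_2(\Z)$, which act on the surface $z=0$ through $\tau$ and through
$\tau'$. These two copies and $z\mapsto z+1$ generate $\Gamma_2$, since they
give all translations and $Z\mapsto-Z^{-1}$.

By Igusa \cite{Ig62}, the forms of even weight on $\Gamma_2$ make up a
polynomial ring
\[
\mathcal R=\C[E_4,E_6,\chi_{10},\chi_{12}],
\]
where $\chi_{10}$ and $\chi_{12}$ are cusp forms, and
$\operatorname{Proj}\mathcal R$ is the Satake compactification of
$\Gamma_2\backslash\hp_2$. We denote the Siegel operator by $\Phi$, so that
$\Phi E_k^{(g)}=E_k^{(g-1)}$. A \emph{component} of a form always means an
irreducible component of its zero set in the half-space.

\subsection{The Eisenstein series}

Write $k=12\nu+4\alpha+6\beta$ with $\alpha\in\{0,1,2\}$ and $\beta\in\{0,1\}$.
By \cite{RS}, $E_k^{(1)}$ vanishes to order $\alpha$ at $\rho$ and to order
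$\beta$ at $i$. Its other zeros modulo $\SL_2(\Z)$ are $\nu$ simple zeros
$e^{i\theta}$ with $\pi/2<\theta<2\pi/3$.

In degree two, the Pl\"ucker coordinates of the pair $\{C,D\}$ give
\begin{equation}\label{sum}
E_k=\sum_{\pm v}\ell_v^{-k},\qquad
\ell_v=a(\tau\tau'-z^2)+b\tau+b'\tau'+2ez+d,
\end{equation}
where $v=(a,b,b',d,e)$ runs, up to sign, over the primitive integer vectors
with $ad=bb'-e^2$. Note that
\begin{equation}\label{al}
a\ell_v=(a\tau+b')(a\tau'+b)-(az-e)^2.
\end{equation}

For a root lattice $\Lambda$, let $a_F(\Lambda)$ be the Fourier coefficient of
$F$ at half the Gram matrix of $\Lambda$, padded with zeros. Put
$\kappa_k=1/(\zeta(1-k)\zeta(3-2k))$. For the Eisenstein series of weight $k$
we have (see \cite{EZ,Ka})
\begin{equation}\label{coeff}
\begin{aligned}
a(A_1)&=2/\zeta(1-k),& a(A_1^2)&=2\kappa_kL(2-k,\chi_{-4}),\\
a(A_2)&=2\kappa_kL(2-k,\chi_{-3}),& a(A_3)&=4\kappa_k(1-2^{k-2}).
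\end{aligned}
\end{equation}
For $k=4$ these are the coefficients of $\vartheta$. The matrices belonging to
$A_1$, $A_2$ and $A_3$ are not sums of two nonzero positive semidefinite
half-integral matrices. Hence, for forms with constant term $1$,
\begin{equation}\label{add}
a_{FG}(A_n)=a_F(A_n)+a_G(A_n)\qquad(n=1,2,3).
\end{equation}
The quantity $a_F(A_1^2)-a_F(A_1)^2$ is additive in the same sense.

\subsection{Zeros near the boundary}\label{boundary}

Let $F\in\mathcal R$ be a form with constant term $1$. It is a holomorphic
function of $\tau$, $z$ and $q'=e^{2\pi i\tau'}$, with value $\Phi F(\tau)$ at
$q'=0$. Let $\tau_0$ be a simple zero of $\Phi F$. By the implicit function
theorem, the zeros of $F$ with $\tau$ near $\tau_0$ form a smooth graph
$\tau=\varphi(z,\tau')$ over a connected region $y'>T(z)$, $z\in\C$.

This graph meets exactly one component of $F$, which we call $D(\tau_0)$. The
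form $F$ vanishes to first order along $D(\tau_0)$. By uniqueness, $D(\tau_0)$
is stable under $z\mapsto z+1$ and $\tau'\mapsto\tau'+1$.

\begin{lemma}\label{ends}
Fix $z\in\Q$. Let $C$ be an irreducible component of the zero set of
$F(\cdot,z,\cdot)$ in $\hp\times\hp$ on which $\tau$ is not constant. Then $C$
contains a path along which $y\to\infty$ and $\tau'$ converges to a zero of
$\Phi F$. The same holds with $\tau$ and $\tau'$ exchanged.
\end{lemma}

\begin{proof}
Translation by $z$ belongs to $\Sp_4(\Q)$, so $F(\cdot,z,\cdot)$ is a modular
form for $\Gamma(N)\times\Gamma(N)$ for some $N\ge3$. The closure $\overline C$
of the image of $C$ in $X(N)\times X(N)$ is therefore an irreducible algebraic
curve. Away from a finite subset of $X(N)$, its first projection is an
unramified covering by smooth points of $Y(N)\times Y(N)$.

Start at a general point of $C$. Move $\tau$ to $i\infty$ along a path which
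avoids the preimage of this finite set, and lift the path to $C$. The image of
the lift converges to a point $(\infty,p)\in\overline C$. On
$\{\infty\}\times X(N)$ our form equals $\Phi F$, which vanishes at no cusp.
Hence $p\in Y(N)$, and $\tau'$ converges to a zero of $\Phi F$ above $p$.
\end{proof}

\section{Joining the zeros of $E_k^{(1)}$}\label{join}

The aim of this section is the following proposition.

\begin{proposition}\label{joined}
Let $k\ge22$. The components $D(\tau_0)$ of $E_k$ attached to the zeros
$\tau_0=e^{i\theta}$ of $E_k^{(1)}$ with $\pi/2\le\theta<2\pi/3$ are all equal.
\end{proposition}

\subsection{Isolating the leading terms}

We work on the slice $z=1/2$.

\begin{lemma}\label{tail}
Let $k\ge20$, $y\ge0.86$ and $y'\ge0.95$. Then
\begin{multline*}
E_k(\tau,\tfrac12,\tau')=1+\sum_{m\in\Z}(\tau+m)^{-k}+\sum_{n\in\Z}(\tau'+n)^{-k}\\
+2\sum_{m,n\in\Z}\bigl((\tau+m)(\tau'+n)-\tfrac14\bigr)^{-k}+R,
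\end{multline*}
where $|R|<0.001$. Moreover, if $p=|\tau+m|\,|\tau'+n|$, then
\begin{equation}\label{psi}
\bigl|(\tau+m)(\tau'+n)-\tfrac14\bigr|^2\ \ge\
\psi(p):=(p-\tfrac14)^2+0.817\ \ge\ 0.928\,p^2.
\end{equation}
\end{lemma}

\begin{proof}
Put $h=yy'\ge0.817$. Choose signs in \eqref{sum} so that $a\ge0$, and so that
$b,b'\ge0$ when $a=0$. The displayed terms are those with $a=0$ and
$b+b'\le1$, and those with $a=1$ and $e\in\{0,1\}$. The bounds below show that
all other terms have $|\ell_v|>1$, so we may take $k=20$ in estimating $R$.

Bounding a sum by the maximum plus the integral gives, for $A,c>0$, $s\ge9$
and real $t$,
\begin{equation}\label{int}
\sum_{n\in\Z}\bigl(A^2+c^2(n+t)^2\bigr)^{-s}\le A^{-2s}(1+0.62A/c).
\end{equation}

Suppose that $a=0$ and $b+b'=r\ge2$. There are at most $2(r+1)$ triples
$(b,b',e)$, and $\im\ell_v\ge0.86r$. Summing over $d$ by \eqref{int}, we find
that these terms contribute at most
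\[
\sum_{r\ge2}2(r+1)(0.86r)^{-20}(1+0.54r)<0.0003.
\]

If $a\ge1$, then $d$ is determined by the other coordinates. Expanding the
square of the absolute value in \eqref{al} and discarding a square gives
\begin{equation}\label{major}
|\ell_v|^2\ge a^2h^2+y'^2(ax+b')^2+y^2(ax'+b)^2+2h(az-e)^2.
\end{equation}
For $a\ge2$ we apply \eqref{int} to $b$, $b'$ and $e$ in turn, with $A=0.817a$
and $c=0.86$. The contribution is at most
\[
\sum_{a\ge2}(0.817a)^{-20}(1+0.59a)^3<0.0006.
\]
For $a=1$ and $e\notin\{0,1\}$ we apply \eqref{int} to $b$ and $b'$, with
$A^2=0.667+1.634(e-\frac12)^2>4.3$. These terms contribute less than $10^{-5}$.
Thus $|R|<0.001$.

Finally, let $w=(\tau+m)(\tau'+n)$. The Cauchy--Schwarz inequality gives
$\re w\le p-2h$, so $|w-\frac14|^2\ge(p-\frac14)^2+h$. The minimum of
$\psi(p)/p^2$ is $0.817/(0.817+\frac1{16})>0.928$.
\end{proof}

\subsection{A path along the arc}

Let $k\ge22$. Let $\theta_1<\dots<\theta_J$ be the odd multiples of $\pi/k$ in
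$[\pi/2,\,2\pi/3-\pi/k]$. Checking the six classes of $k$ modulo $12$ shows
that $J=\nu+\beta$. Also $\theta_1=\pi/2$ if $4\nmid k$, and
$\theta_1=\pi/2+\pi/k$ if $4\mid k$.

For $\theta_1\le\theta\le\theta_J$ we define
\[
u(\theta)=1+e^{-ik\theta},\qquad
\tau'(\theta)=e^{i\theta_1}u(\theta)^{-1/k},\qquad
B_\theta=\{e^{i\theta+\xi/k}:|\xi|\le\tfrac12\}.
\]
Here $\re u\ge0$, and we take the principal power. The function $u$ vanishes
exactly at the $\theta_j$, where we read $\tau'=i\infty$. Thus
$q'=e^{2\pi i\tau'(\theta)}$ is continuous in $\theta$. For
$\tau=e^{i\theta+\xi/k}$ and $\tau'=\tau'(\theta)$, our main term is
\begin{equation}\label{mainterm}
1+\tau^{-k}+\tau'^{-k}=e^{-ik\theta}(e^{-\xi}-1).
\end{equation}

\subsection{Estimating the remaining terms}

\begin{lemma}\label{error}
If $\tau\in B_\theta$ and $\tau'=\tau'(\theta)$, then
\[
|E_k(\tau,\tfrac12,\tau')-1-\tau^{-k}-\tau'^{-k}|\le0.346.
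\]
\end{lemma}

\begin{proof}
The case $\tau'=i\infty$ follows from the estimates below by letting
$|\tau'|\to\infty$, so we assume that $\tau'$ is finite.

We have $|\tau|\ge e^{-1/(2k)}>0.977$ and $-0.52<x<0.024$. In particular
$|\tau-1|^2>1.9$. With $\delta=2.64/k\le0.12$ we have
$\pi/2-1/44\le\arg\tau\le2\pi/3-\delta$, so
\[
y\ge(1-0.19\delta)(0.866+0.44\delta)>0.86.
\]
Furthermore,
\[
|\tau+1|\ge2\cos\Bigl(\frac\pi3-\frac\pi{2k}\Bigr)-(e^{1/(2k)}-1)\ge1+\frac{2.15}k .
\]
It follows that
\begin{equation}\label{s1}
|\tau+1|^{-k}<0.13,\qquad \sum_{m\ne0,1}|\tau+m|^{-22}<0.001.
\end{equation}

Next, $|\tau'|\ge2^{-1/k}>0.9689$. Since $k\ge24$ when $4\mid k$, we also have
$|\arg\tau'-\pi/2|\le\pi/16$. Hence $y'>0.95$ and
\[
|\tau'+n|^2\ge\bigl(1-\sin\tfrac\pi{16}\bigr)(|\tau'|^2+n^2).
\]
This gives $|\tau'\pm1|^2>1.56$ and
\begin{equation}\label{s2}
\sum_{n\ne0}|\tau'+n|^{-22}<0.016,\qquad\sum_{|n|\ge2}|\tau'+n|^{-22}<10^{-6}.
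\end{equation}

We may now apply Lemma \ref{tail}. Every term of its double sum has
$p\ge0.9466$, so $\psi(p)>1$ and the term is at most $\psi(p)^{-11}$ in
absolute value. Six of these terms are bounded in the following table.
\[
\begin{array}{|c|c|c|}\hline
(m,n)&\text{lower bound for }p&\text{total contribution}\\\hline
(0,0)&0.9466&<0.055\\
(1,0)&1&<0.030\\
(0,\pm1),\ (1,\pm1)&1.22&<0.009\\\hline
\end{array}
\]
For the others we use \eqref{psi}, \eqref{s1} and \eqref{s2}, together with
$|\tau|^{-22}+|\tau+1|^{-22}<2.65$ and $|\tau'|^{-22}\le2$. They contribute at
most
\[
0.928^{-11}\bigl(0.001\cdot2.016+2.65\cdot10^{-6}\bigr)<0.005.
\]
The total error is therefore at most
\[
0.13+0.001+0.016+2(0.055+0.030+0.009+0.005)+0.001=0.346.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{joined}}

On the circle $|\xi|=1/2$ the power series gives
$|e^{-\xi}-1|\ge2-e^{1/2}>0.35$. By \eqref{mainterm}, Lemma \ref{error} and
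Rouch\'e's theorem, the function $E_k(\cdot,\frac12,\tau'(\theta))$ has exactly
one zero $\tau(\theta)$ in $B_\theta$. This zero is simple and depends
continuously on $\theta$.

The point $\tau_j=\tau(\theta_j)$ is a zero of $E_k^{(1)}$. It lies on the unit
circle, since $\tau\mapsto1/\bar\tau$ preserves both $B_{\theta_j}$ and the
zeros of $E_k^{(1)}$. If $\theta_1=\pi/2$, then $\tau_1=i$. The sets
$B_{\theta_j}$ are disjoint and $J=\nu+\beta$, so $\tau_1,\dots,\tau_J$ are all
the zeros named in the proposition.

For $\theta_j<\theta<\theta_{j+1}$, the points
$(\tau(\theta),\frac12,\tau'(\theta))$ form a path in the zero set of $E_k$,
and $\partial E_k/\partial\tau\ne0$ along it. A path of smooth points stays in
one component. At both ends of this path $y'\to\infty$, while $\tau$ tends to
$\tau_j$ at one end and to $\tau_{j+1}$ at the other. Hence
$D(\tau_j)=D(\tau_{j+1})$. \qed

\section{Factoring $E_k^{(g)}$}\label{factor}

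We first factor $E_k$ in Igusa's ring.

\begin{proposition}\label{ring}
If $k\ne8,14$, then $E_k$ is irreducible in $\mathcal R$. Moreover $E_8=E_4^2$
and $E_{14}=E_4P$, where $P$ is irreducible of weight $10$.
\end{proposition}

To prove this, suppose that $E_k=FG$, where $F,G\in\mathcal R$ have positive
weight and constant term $1$. Then $\Phi F\cdot\Phi G=E_k^{(1)}$, and each of
$\Phi F$ and $\Phi G$ has a zero in $\hp$.

\subsection{The case when $k\ge20$}

One of the factors, say $\Phi F$, vanishes at every zero of $E_k^{(1)}$ outside
the orbit of $\rho$. For $k\ge22$ this follows from Proposition \ref{joined},
and for $k=20$ there is only one such orbit. These zeros are simple, so
$\Phi G$ vanishes only on the orbit of $\rho$, to order at most $2$. Thus $G$
has weight $4$ or $8$, and $E_4$ divides $E_k$. The next lemma rules this out.

\begin{lemma}
There is a zero of $E_4$ at which $E_k\ne0$ for every $k\ge20$.
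\end{lemma}

\begin{proof}
Take $\tau=\tau'=-\frac12+iy$ and $z=\frac12$, and put $t=e^{-2\pi y}$. Since
$E_4=\vartheta$, we have
\[
E_4(\tau,\tfrac12,\tau)=\sum_{r,s}(-1)^{(r,s)}(-t)^{((r,r)+(s,s))/2}
=1-480t+8160t^2+\cdots,
\]
where $r$ and $s$ run over the $E_8$ lattice. Here
$8160=2\cdot2160+240(126+2-112)$. The coefficient of $t^n$ is real and at most
$480\sigma_7(n)$ in absolute value.

At $t=1/450$ the first three terms add up to less than $-0.026$, and the rest
contribute less than $0.012$. As $t\to0$ the sum tends to $1$. So there is a
zero with $y>\log(450)/(2\pi)>0.97$.

At this zero $|\tau|^2=|\tau+1|^2>1.19$. Therefore
$\sum_m|\tau+m|^{-20}<0.352$, and the terms with $m\ne0,1$ add up to less than
$2\cdot10^{-5}$. By \eqref{psi}, the double sum in Lemma \ref{tail} is at most
\[
4\psi(1.19)^{-10}+0.928^{-10}\cdot2\cdot0.352\cdot2\cdot10^{-5}<0.02
\]
in absolute value. Hence $|E_k-1|<0.704+0.04+0.001<1$.
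\end{proof}

\subsection{The case when $k\le18$}

For $k=4,6,12$ the form $E_k^{(1)}$ has a single orbit of zeros, and they are
simple, so there is no factorization.

For $k=10$ and $14$ we use the following values of
$w_k=(a(A_2),a(A_3))$, obtained from \eqref{coeff}:
\begin{equation}\label{wk}
\begin{aligned}
w_4&=(13440,\ 362880),& w_6&=(44352,\ -1995840),\\
w_{10}&\approx(5180.3,\ -44087.1),& w_{14}&\approx(16.2,\ -3.6).
\end{aligned}
\end{equation}
The only reducible form of weight $10$ with constant term $1$ is $E_4E_6$. The
first entries in \eqref{wk}, together with \eqref{add}, show that
$E_{10}\ne E_4E_6$ and $E_{14}\ne E_4^2E_6$. Every form of weight $8$ or $14$
in $\mathcal R$ is divisible by $E_4$. This settles $k=8$, $10$ and $14$.

For $k=16$ or $18$, the zeros of $E_k^{(1)}$ force one factor, say $F$, to have
weight $12$, and $G$ to be $E_4$ or $E_6$. Consider the additive quantity
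\[
\lambda(F)=a_F(A_1^2)-10a_F(A_2)-a_F(A_1)^2 .
\]
By \eqref{coeff}, $\lambda(E_4)=-161760$ and $\lambda(E_6)=-531216$. Every form
of weight $12$ satisfies
\[
a(A_1^2)-10a(A_2)=46a(A_1).
\]
Indeed, for $E_4^3$ and $E_6^2$ this follows from these two values, and for
$\chi_{12}$ we have $a(A_1)=0$ and $a(A_1^2)=10a(A_2)$ (see \cite{EZ}). Hence
$\lambda(F)=46a_F(A_1)-a_F(A_1)^2$. The number
$a_F(A_1)=a_{E_k}(A_1)-a_G(A_1)$ is real, so $\lambda(F)\le529$ and
$\lambda(E_k)<-160000$.

On the other hand, for $k=16$ and $18$ the coefficients $a(A_1)$, $a(A_2)$ and
$a(A_1^2)$ in \eqref{coeff} are less than $25$ in absolute value. This gives
$|\lambda(E_k)|<900$, a contradiction. Proposition \ref{ring} is proved.

\subsection{From the quotient to the half-space}

\begin{proposition}\label{two}
The forms $P$ and $E_k$, for $k\ne8,14$, are totally prime.
\end{proposition}

\begin{proof}
Let $F$ be one of these forms, let $w$ be its weight, and put $f=\Phi F$. By
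Proposition \ref{ring}, the zero set of $F$ in $\Gamma_2\backslash\hp_2$ is
irreducible. So $\Gamma_2$ permutes the components of $F$ transitively. They
have multiplicity one, because $f$ has a simple zero. It remains to find a
component which is stable under $\Gamma_2$.

Suppose first that $w=12$ or $w\ge16$. Garrett's pullback formula \cite{Ga}
states that
\[
F(\tau,0,\tau')=f(\tau)f(\tau')+\sum_\phi c_\phi\,\phi(\tau)\phi(\tau'),
\qquad c_\phi\ne0,
\]
where $\phi$ runs over the normalized cuspidal eigenforms of weight $w$. The
sum is not empty, so $F(\tau,0,\tau')$ is not the product of a form in $\tau$
and a form in $\tau'$. Its zero set therefore has an irreducible component $C$
on which neither $\tau$ nor $\tau'$ is constant. Let $D$ be a component of $F$
containing $C$.

Let $\gamma$ belong to the first copy of $\SL_2(\Z)$. By Lemma \ref{ends},
$\gamma C$ contains a path with $y\to\infty$ and $\tau'\to\tau_0$, where
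$f(\tau_0)=0$. This zero is simple. Indeed, every elliptic modular form of
weight $w$ is divisible by $\epsilon=(E_4^{(1)})^\alpha(E_6^{(1)})^\beta$. So
$F(\tau,0,\tau')/\epsilon(\tau')$ is holomorphic and vanishes on $\gamma C$,
and $\tau_0$ is a zero of $f/\epsilon$.

It follows that $\sigma\gamma D=D(\tau_0)$. Hence $\gamma D$ is stable under
$\tau\mapsto\tau+1$ and $z\mapsto z+1$. The conjugates of $\tau\mapsto\tau+1$
generate $\SL_2(\Z)$, so $D$ is stable under the first copy of $\SL_2(\Z)$ and
under $z\mapsto z+1$. By symmetry it is also stable under the second copy, and
thus under $\Gamma_2$.

Now suppose that $w\in\{4,6,10\}$. Then $F$ is even in $z$,
$F(\tau,0,\tau')=f(\tau)f(\tau')$, and all zeros of $f$ are simple. The
restriction of $wF_{zz}-2F_{\tau\tau'}$ to $z=0$ is a cusp form of weight $w+2$
in each variable \cite[\S3]{EZ}. Thus
\[
F_{zz}(\tau,0,\tau')=\frac2wf'(\tau)f'(\tau')+c\,\Delta(\tau)\Delta(\tau'),
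\]
where $c=0$ unless $w=10$. For $w=10$, Ramanujan's differential equations show
that $f'/(2\pi i\Delta)$ equals $576$ at $\rho$ and $-864$ at $i$. These
numbers have different squares. So in every case $f$ has a zero $\tau_0$ with
$F_{zz}(\tau_0,0,\tau_0)\ne0$.

The Taylor series of $F$ at $(\tau_0,0,\tau_0)$ then begins with the quadratic
form
\[
f'(\tau_0)^2(\tau-\tau_0)(\tau'-\tau_0)+\tfrac12F_{zz}(\tau_0,0,\tau_0)z^2,
\]
which has rank three and is irreducible. Hence only one component $D$ passes
through this point, and $\sigma D=D$. It contains the curve
$\{\tau_0\}\times\{0\}\times\hp$, so $D=D(\tau_0)$, and $D$ is stable under
$z\mapsto z+1$. It is the only component containing this curve, so it is stable
under the second copy of $\SL_2(\Z)$. Together with $\sigma$, these
transformations generate $\Gamma_2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Propositions \ref{ring} and \ref{two} give the case $g=2$. For $g\ge3$ we use
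three known results.
\begin{enumerate}
\item[(a)] The divisor on $\hp_g$ of a nonzero modular form has finitely many
irreducible components \cite{MS}.
\item[(b)] If $\Gamma$ has finite index in $\Gamma_g$, then a positive multiple
of any effective $\Gamma$-invariant divisor on $\hp_g$ is the divisor of a
modular form on $\Gamma$. For $\Gamma=\Gamma_g$ no multiple is needed (see
\cite{Fr83,Fr91,Ts1}).
\item[(c)] In level one there are no nonzero cusp forms of degree $3$ and
weight less than $12$ \cite{Ts2}, or of degree $4$ and weight $4$ \cite{DI}.
\end{enumerate}

By (a) we may write $E_k^{(g)}=f_1\cdots f_r$, where each $f_j$ is an
irreducible holomorphic function. A subgroup of finite index preserves all of
their divisors. By (b), for some $m\ge1$ there are modular forms $F_j$ on this
subgroup, of positive weight, with the same divisors as the $f_j^m$. A modular
form of degree at least two without zeros is constant, by Koecher's principle.
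Since $\hp_g$ is simply connected, we may therefore arrange that $F_j=f_j^m$,
keeping $f_1\cdots f_r=E_k^{(g)}$.

For $Z\in\hp_2$, evaluate these functions at
$\operatorname{diag}(Z,iT,\dots,iT)$ and let $T\to\infty$. Then $F_j$ tends to
$\Phi^{g-2}F_j$ locally uniformly. By Montel's theorem, along a subsequence
each $f_j$ tends to a holomorphic function $h_j$ on $\hp_2$, and
\[
h_j^m=\Phi^{g-2}F_j,\qquad h_1\cdots h_r=E_k .
\]
Each $h_j$ has a zero, since $h_j^m$ is a nonzero modular form of positive
weight. The case $g=2$ now shows that $r=1$ if $k\ne8,14$, and that $r\le2$
otherwise.

Suppose that $k\in\{8,14\}$ and $r=2$. The group $\Gamma_g$ is perfect, so it
preserves the divisors of both $f_1$ and $f_2$. By (b), $E_k^{(g)}=FG$ with $F$
and $G$ of level one. By Proposition \ref{ring}, their weights are $4$ and
$k-4$.

Let $k=14$, and apply $\Phi^{g-3}$. By (c), in degree three the forms of weight
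$4$ are the multiples of $\vartheta$, and those of weight $10$ are spanned by
$\vartheta E_6^{(3)}$ and $E_{10}^{(3)}$. So for some $t\in\C$,
\[
E_{14}^{(3)}=\vartheta\bigl(t\,\vartheta E_6^{(3)}+(1-t)E_{10}^{(3)}\bigr).
\]
Then \eqref{add} gives $w_{14}-w_4-w_{10}=t(w_4+w_6-w_{10})$. By \eqref{wk},
both entries on the left are negative, while the entries of $w_4+w_6-w_{10}$
have opposite signs. This is impossible.

Let $k=8$. If $g=3$, then (c) gives $E_8^{(3)}=\vartheta^2$, which is the third
exception. If $g\ge4$, then applying $\Phi^{g-4}$ and (c) gives
$E_8^{(4)}=\vartheta^2$. But Siegel's formula expresses $E_8^{(4)}$ as an
average, with positive weights, of $\vartheta^2$ and the theta series of
$D_{16}^+$. These two series differ in degree four \cite{Wi}. This
contradiction completes the proof. \qed

\section{Eisenstein series on orthogonal groups}\label{orth}

Let $L\ne0$ be an even positive definite lattice, and put $Q(z)=(z,z)/2$. The
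symmetric domain of $U\oplus U\oplus L(-1)$ is the convex tube
\[
\hp_L=\{(\tau,z,\tau')\in\hp\times(L\otimes\C)\times\hp:\ yy'>Q(\im z)\}.
\]
For even $k>\operatorname{rank}L+2$ we define
\begin{equation}\label{EL}
E_{k,L}=\sum_{\pm v}\ell_v^{-k},\qquad
\ell_v=a(\tau\tau'-Q(z))+b\tau+b'\tau'+(e,z)+d.
\end{equation}
Here $v=(a,b,b',d,e)\in\Z^4\times L$ runs over the vectors with $ad=bb'-Q(e)$
for which $a,b,b',d$ and $(e,L)$ generate $\Z$. For $L=A_1$ this is
\eqref{sum}. The series is symmetric under $\sigma$ and tends to
$E_k^{(1)}(\tau)$ as $y'\to\infty$. Section \ref{boundary} applies to it
without change, with $z\in L\otimes\Q$ in Lemma \ref{ends}.

We say that a component \emph{reaches} a zero $\tau_0$ of $E_k^{(1)}$ if it
contains a sequence with $\tau\to\tau_0$, $z$ bounded and $y'\to\infty$. For
bounded $z$ and large $y'$, there are no zeros with $\tau$ on a small circle
about $\tau_0$. By the argument principle, such a component then has a point
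with $\tau$ inside this circle above every one of these pairs $(z,\tau')$.

\subsection{The component at the boundary}

\begin{lemma}\label{unique}
For large $k$, exactly one component $D$ of $E_{k,L}$ reaches a zero of
$E_k^{(1)}$. It has multiplicity one, and $\sigma D=D$.
\end{lemma}

\begin{proof}
Fix $z_0\in L\otimes\Q$ with $z_0\notin L$, and let $\mu>0$ be the minimum of
$Q$ on $z_0+L$. Let $\tau$ be within $O(1/k)$ of the arc
$\{e^{i\theta}:\pi/3\le\theta\le2\pi/3\}$. Let $\tau'=e^{i\theta_1+\eta/k}$,
with $\im\eta$ bounded and $\re\eta$ bounded below. We claim that, uniformly,
\begin{equation}\label{approx}
E_{k,L}(\tau,z_0,\tau')=E_k^{(1)}(\tau)+\tau'^{-k}+o(1)\qquad(k\to\infty).
\end{equation}

The terms with $a=b'=0$ add up to $E_k^{(1)}(\tau)$. Every other term with
$a=0$, except $\ell_v=\pm\tau'$, has $|\ell_v|>1.3$ for large $k$. Inequality
\eqref{major} holds with $Q(az_0-e)$ in place of $(az-e)^2$. For large $k$ it
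gives $|\ell_v|>1.7$ when $a\ge2$, and
\[
|\ell_v|^2\ge y'^2|\tau+b'|^2+2yy'\mu>1+\mu
\]
when $a=1$. For a fixed large exponent, the sum of the absolute values of the
terms is bounded on our region. This proves \eqref{approx}.

By \eqref{approx}, the argument of Section \ref{join} applies on the whole
range $\pi/3+\pi/k\le\theta\le2\pi/3-\pi/k$, with error at most $0.13+o(1)$. So
all zeros on the open arc give the same component $D$, of multiplicity one. In
particular $D$ is stable under the element $\tau\mapsto-1/\tau$ of $\SL_2(\Z)$.

We next look near $\rho$. Put $\tau=\rho e^{\xi/k}$, and let $k\to\infty$ in a
fixed class modulo $6$. By \eqref{approx}, $E_{k,L}(\tau,z_0,\tau')$ converges,
locally uniformly in $(\xi,\eta)\in\C^2$, to $H(\xi)-e^{-\eta}$, where
\[
H(\xi)=1+\rho^{-k}e^{-\xi}+(\rho+1)^{-k}e^{-(\rho+1)\xi}.
\]
The function $H$ has a simple zero, because the estimate of Lemma \ref{error}
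on $B_{\theta_J}$ passes to the limit. The smooth curve $H(\xi)=e^{-\eta}$ is a
covering of $\C\setminus H^{-1}(0)$ with group $2\pi i\Z$. A loop around a
simple zero generates this group, so the curve is connected.

Choose a disc $B$ about $\xi=0$, of radius at least $10$, with no zero of $H$
on its boundary. Choose a real $\eta_0$ with
$e^{-\eta_0}<\frac12\min_{\partial B}|H|$. For large $k$ there are no zeros
with $\xi\in\partial B$ and $\eta\ge\eta_0$. By the argument principle, a
component which reaches a zero with $\xi\in B$ therefore has a point with
$z=z_0$, $\xi\in B$ and $\eta=\eta_0$.

As $k\to\infty$, all such points approach a finite subset of the limit curve.
Join this subset by paths in the curve. The $\eta$-derivative of the limit
function never vanishes, so for large $k$ these paths persist as paths of
smooth points of the divisor. Hence only one component reaches the zeros with
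$\xi\in B$.

These zeros include $\tau_J$, its images under the stabilizer of $\rho$, and
$\rho$ itself if it is a zero. So the component in question is $D$, and $D$ is
stable under the stabilizer of $\rho$. It is thus stable under $\SL_2(\Z)$, and
it is the only component reaching any zero of $E_k^{(1)}$.

Finally, $\tau$ is not constant on the paths of Section \ref{join}, which lie
in $D$. By Lemma \ref{ends}, $\sigma D$ reaches a zero. Hence $\sigma D=D$.
\end{proof}

\subsection{Proof of Theorem \ref{orthmain}}

Let $D'$ be any component of $E_{k,L}$. Suppose that $D'$ meets a slice on
which $z$ is constant and rational. Then it contains an irreducible component
of the zero set in that slice, and one of $\tau$, $\tau'$ is not constant on
this curve. By Lemma \ref{ends}, $D'$ or $\sigma D'$ reaches a zero of
$E_k^{(1)}$. Lemma \ref{unique} then gives $D'=D$.

Suppose instead that $D'$ misses every rational slice. So does the union $D''$
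of its integral translates, which is again a union of components. Since $\hp_L$
is convex, $D''$ is the zero set of a holomorphic function $f$. No slice is
contained in $D''$, so Hurwitz's theorem shows that $f$ has no zeros with $z$
real.

Let $\mathcal C$ be the cone of imaginary parts of points of $\hp_L$. By
periodicity, the imaginary parts of the points of $D''$ form a closed subset of
$\mathcal C$. Its complement contains the ray $\{(t,0,t):t>0\}$. For large $T$
it also contains $(T,0,T)+\mathcal C$, where the Fourier expansion shows that
$E_{k,L}$ is close to $1$. These two sets lie in one connected component
$\Omega$ of the complement, and their convex hull is $\mathcal C$.

Bochner's tube theorem \cite[Theorem 2.5.10]{Ho} states that a holomorphic
function on the tube over a connected open set extends to the tube over its
convex hull. Thus $1/f$ extends from the tube over $\Omega$ to all of $\hp_L$.
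Then $f$ has no zeros, which is absurd. Hence $D$ is the only component of
$E_{k,L}$. \qed

\end{document}
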